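\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}

\newcommand{\g}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\V}{\mathbb V}
\newcommand{\Sc}{\mathbb S}
\newcommand{\cc}{\mathcal C}
\newcommand{\cm}{\mathcal M}
\newcommand{\cn}{\mathcal N}
\newcommand{\co}{\mathcal O}
\newcommand{\one}{\mathbf 1}
\newcommand{\lam}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\hcf}{HC^{\mathrm{fin}}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
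\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{theorem}

\title[Noetherianity in Deligne categories]{Noetherianity of Harish-Chandra modules in Deligne categories and of quadratic twisted commutative algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Harish-Chandra bimodules of finite $K$-type in the Deligne category $\Rep(GL_t)$, $t\notin\Z$, are noetherian and finitely presented, so that they form an abelian category. The same holds for all classical symmetric pairs in complex rank. To obtain this we solve the noetherianity problem for twisted commutative algebras in degree two: in characteristic zero, every such algebra that is finitely generated in degrees at most two is noetherian.
\end{abstract}

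\maketitle

\section{Introduction}

The categories $\Rep(GL_t)$, $\Rep(O_t)$ and $\Rep(Sp_t)$ of \cite{DM,D} give a meaning to classical groups whose rank is a complex number. Etingof \cite{E} proposed to base on them a theory of real reductive groups. He defined Harish-Chandra modules for all classical symmetric pairs, with a Deligne category replacing the representations of the maximal compact subgroup $K$. For bimodules over $\gl_t$, Utiralova \cite{U1} found all pairs of central characters for which the category $HC_{\chi,\psi}$ is nonzero. In \cite{U2} she constructed, partly with Hu, bimodules of \emph{finite $K$-type}, that is, bimodules in which every simple object has finite multiplicity.

This paper concerns the finiteness property on which the classical theory rests. Harish-Chandra modules are finitely generated by definition, and they form an abelian category because enveloping algebras are noetherian. In complex rank the Hilbert basis theorem fails, and a subbimodule of a Harish-Chandra bimodule need not be finitely generated (Lemma \ref{lcounter}).

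Our main result, Theorem \ref{tmain}, says that \emph{every Harish-Chandra module of finite $K$-type is noetherian and has a resolution by finitely generated free modules}. In particular, these modules form an abelian category. This holds for all of Etingof's symmetric pairs and all non-integer values of the parameters. The same theorem covers parabolic Verma modules.

The proof goes through twisted commutative algebras (tca's), which are commutative algebras with a polynomial action of $GL_\infty$. A basic problem about them asks whether finitely generated tca's are noetherian in characteristic zero. The answer is yes for generators of degree one \cite{Sn1}. In degree two, Nagpal, Sam and Snowden \cite{NSS} treated the coordinate ring of one symmetric form, of one skew-symmetric form, and of one matrix under $GL_\infty\times GL_\infty$. Sam and Snowden \cite{SS} added one linear form to the first two cases. Draisma \cite{Dr} proved the topological version, a chain condition on closed subsets, in all degrees. As far as we know, the problem itself was open already for two symmetric forms. Harish-Chandra modules lead to arbitrarily many forms, one for each power of the matrix of generators of the Lie algebra. In Theorem \ref{ttca} we prove that \emph{every tca finitely generated in degrees at most two is noetherian}. We do not settle the problem in higher degrees.

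From \cite{NSS} we take the use of Koszul homology and of bounded algebras, and the division into a torsion case and a generic case. Differentiating an equation of minimal degree is Draisma's idea, and detecting nilpotence on super vector spaces is Snowden's \cite{Sn2}. We add two steps. The first is a descent along a finite-dimensional projective space, modelled on Formanek's proof of the Eakin--Nagata theorem \cite{F}, which removes one form at a time. The second is a shift functor, similar to the one used for FI-modules, which handles the generic case over an arbitrary bounded base.

\section{Preliminaries}

\subsection{Notations}

Let $\cc$ be a finite external tensor product of categories $\Rep(GL_t)$, $\Rep(O_t)$, $\Rep(Sp_t)$ over $\C$, whose tautological objects have non-integer dimensions. It is semisimple \cite{D}. Let $H$ be the direct sum of the tautological objects and their duals. Every object of $\cc$ is a summand of a finite sum of tensor powers of $H$. The space $\Hom(H^{\otimes n},H^{\otimes n'})$ is spanned by \emph{Brauer diagrams}: one divides the $n+n'$ factors into pairs and puts on each pair a morphism $H\to H$, $H\otimes H\to\one$ or $\one\to H\otimes H$.

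Let $k$ be any field of characteristic zero. Subspaces of super vector spaces are always graded. We fix a superspace $\V$ over $k$ with a countable basis containing infinitely many vectors of each parity. A \emph{coordinate subspace} $W\subset\V$ is the span of a part of this basis, and $\gl(W)$ consists of the matrices with finitely many nonzero entries.

\subsection{Basic results and definitions}

A \emph{polynomial functor} $M$ is a sequence of $k[S_n]$-modules $M_n$, $n\ge0$. Its value on a superspace $W$ is
$$
M(W)=\bigoplus_n M_n\otimes_{S_n}W^{\otimes n}.
$$
For $f\in M_n$ we write $f(w_1,\dots,w_n)$ for the class of $f\otimes w_1\otimes\dots\otimes w_n$. Polynomial functors form a semisimple symmetric monoidal category whose simple objects are the Schur functors $\Sc_\lam$. Evaluation on $W$ is exact and preserves tensor products. Evaluation on the even space $k^\infty$ identifies this category with the category of polynomial representations of $GL_\infty$.

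\begin{theorem}[\cite{BR,Se}]\label{thook}
If $\dim W=(a|b)$, then $\Sc_\lam(W)\ne0$ if and only if $\lam_{a+1}\le b$. The nonzero $\gl(W)$-modules $\Sc_\lam(W)$ are absolutely irreducible and pairwise non-isomorphic. For any superspaces $L,W$ we have $\Sym(L\otimes W)=\bigoplus_\lam\Sc_\lam(L)\otimes\Sc_\lam(W)$.
\end{theorem}

Consequently, every $\gl(\V)$-stable subspace of $M(\V)$ equals $N(\V)$ for a unique subfunctor $N\subset M$.

\begin{definition}
A tca is a commutative algebra $A$ in the category of polynomial functors. Its modules and ideals are taken in the same category. An algebra or a module is finitely generated if it is generated by a subfunctor of finite length. We call $A$ quadratic if it is finitely generated in degrees $0,1,2$. We call $A$ noetherian if every finitely generated $A$-module satisfies the ascending chain condition.
\end{definition}

\begin{definition}
A polynomial functor is bounded if there is an $r$ such that $\lam_{r+1}\le r$ for all of its constituents $\Sc_\lam$.
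\end{definition}

The term used in \cite{NSS} is ``essentially bounded''. By Theorem \ref{thook}, the condition says that all constituents occur in the functor $W\mapsto\Sym(k^{r|r}\otimes W)$. Hence tensor products of bounded functors are bounded. Also, if $M$ is bounded and $L$ is a finite-dimensional superspace, then $W\mapsto M(L\oplus W)$ is bounded. In such statements we take $W$ even and forget the parity of the values.

\begin{lemma}[\cite{NSS}]\label{lbounded}
A finitely generated bounded tca $B$ is noetherian.
\end{lemma}

\begin{proof}
A finitely generated $B$-module $M$ is bounded, so its submodules are determined by their values on $W=k^{r|r}$ for some $r$. Now $M(W)$ is a finitely generated module over the finitely generated supercommutative algebra $B(W)$, which is noetherian.
\end{proof}

\subsection{Annihilators and the generic fibre}

The results of this subsection are versions of results in \cite{NSS}, \cite{Sn2} and \cite{BDES,Sn3}, respectively. We prove them in the form we need. Let $A$ be any tca. For a module $N$, the annihilator of $N(\V)$ in $A(\V)$ is $\gl(\V)$-stable, so it is the value of an ideal $\Ann N$.

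\begin{lemma}\label{lann}
Let $a\in A(\V)$ be even, let $y\in M(\V)$ be even or odd, and suppose that $ay=0$. Then a power of $a$ kills $N(\V)$, where $N\subset M$ is the submodule generated by $y$.
\end{lemma}

\begin{proof}
If $a^jy'=0$, then $a^{j+1}\xi y'=0$ for all $\xi\in\gl(\V)$, by the Leibniz rule. Write $\V=L\oplus W$, where $L$ is a finite-dimensional coordinate subspace and $y\in M(L)$. The $\gl(L)$-module $Y$ generated by $y$ is finite-dimensional, so it is killed by some $a^j$. Let $d$ be the largest degree occurring in $y$, and let $\n=\Hom(L,W)$. By the PBW theorem, the $\gl(\V)$-module generated by $y$ is $\sum_{i\le d}\n^iY$. It is killed by $a^{j+d}$ and generates $N(\V)$ over $A(\V)$.
\end{proof}

For $h\in A_p$ and $\eps\in(\Z/2)^p$, let $L_\eps$ be the superspace with basis $u_1,\dots,u_p$ of parities $\eps_1,\dots,\eps_p$. Put
$$
h_\eps=h(u_1,\dots,u_p)\in A(L_\eps).
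$$

\begin{lemma}\label{lparity}
If all the elements $h_\eps$ are nilpotent, then the ideal $(h)$ generated by $h$ is nilpotent.
\end{lemma}

\begin{proof}
The ideal $(h)^n$ is generated by the product $w_n\in A_{pn}$ of $n$ copies of $h$. The group $(S_n)^p$ acts on $A_{pn}$, its $i$-th factor permuting the $i$-th arguments of these copies. The diagonal subgroup fixes $w_n$. Let $e^i_0(l)$ and $e^i_1(l)$ be the symmetrizer and the antisymmetrizer of $S_l\subset S_n$ in the $i$-th factor. Choose $l$ with $h_\eps^l=0$ for all $\eps$. This equality means that $\prod_ie^i_{\eps_i}(l)$ kills $w_l$. Hence it kills $w_n$ for all $n\ge l$.

Put $n_p=l$, $n_{i-1}=n_i^2$ and $n=n_0$, and suppose that $w_n\neq0$. We choose $\eps_1,\eps_2,\dots$ in turn so that
$$
w^{i}=e^i_{\eps_i}(n_i)\cdots e^1_{\eps_1}(n_1)\,w_n\ne0 .
$$
The vector $w^{i-1}$ is fixed by the diagonal $S_{n_{i-1}}$. So if it is killed by both $e^i_0(n_i)$ and $e^i_1(n_i)$, then it is killed by their conjugates, and hence by the two-sided ideal they generate in $k[S_{n_{i-1}}]$. This ideal is the whole algebra, because a partition of $n_i^2$ has a row or a column of length at least $n_i$. Thus the choice is possible.

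On the other hand, $e^i_{\eps_i}(n_i)=e^i_{\eps_i}(n_i)e^i_{\eps_i}(l)$, so $w^p=0$. This is a contradiction.
\end{proof}

We call $A\neq0$ \emph{prime} if a product of two nonzero ideals is nonzero. Let $A$ be prime, and let $\p$ be the ideal of nilpotent elements of $A(\V)$. It contains all odd elements. By Lemma \ref{lparity}, it contains no nonzero $\gl(\V)$-stable ideal.

The ideal $\p$ is prime. Indeed, suppose that $a,b$ are even, $a^jb^j=0$ and $b^j\ne0$. By Lemma \ref{lann}, a power of $a$ kills a nonzero ideal, so that power is zero.

Let $O=A(\V)_\p$ and let $\kappa$ be its residue field. The \emph{generic fibre} of a module $M$ is
$$
\omega(M)=\kappa\otimes_{A(\V)}M(\V).
$$

\begin{lemma}\label{lfree}
If $A$ is prime and $M$ is finitely generated, then $M(\V)_\p$ is a free $O$-module.
\end{lemma}

\begin{proof}
Let $Y\subset M$ be a generating subfunctor of finite length. Consider decompositions $\V=L\oplus W$ into coordinate subspaces with $\dim L<\infty$. Up to parity, the $\gl(W)$-module $Y(\V)$ is a finite sum of modules $\Sc_\lam(W)$. Consider also $\gl(W)$-submodules $Y'\oplus Y''\subset Y(\V)$ such that
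\begin{enumerate}
\item[(a)] $Y'\oplus Y''$ generates $M(\V)_\p$ over $O$;
\item[(b)] the kernel of $\kappa\otimes(Y'\oplus Y'')\to\omega(M)$ lies in $\kappa\otimes Y''$.
\end{enumerate}
For instance, we can take $Y'=0$ and $Y''=Y(\V)$. Record the number of simple summands of $Y''$ in each degree, and compare such records lexicographically, starting from the highest degree. This is a well-order. Choose $(L,Y',Y'')$ with the least record. We claim that $Y''=0$.

Otherwise write $Y''=Z\oplus Y'''$, where $Z\simeq\Sc_\lam(W)$ has maximal degree $d$. The kernel in (b) does not lie in $\kappa\otimes Y'''$, since then we could move $Z$ into $Y'$. After lifting and clearing denominators, we get a relation $\rho\in A(\V)\otimes(Y'\oplus Y'')$, of pure parity, which vanishes in $M(\V)$ and has $Z$-component $\sum a_i\otimes z_i$. Here the $z_i$ are linearly independent and of pure parity, and $a_1\notin\p$.

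Split $W=L_1\oplus W_1$ so that $L_1$ is finite-dimensional and $\rho$ involves only $L\oplus L_1$. Then $z_i\in\Sc_\lam(L_1)$. We have $Z=\Sc_\lam(W_1)\oplus Z^-$, where $Z^-$ has degree less than $d$ in $W_1$. The subalgebra $\n=\Hom(L_1,W_1)$ of $\gl(W)$ is abelian, and its action identifies $\Sym^d\n$ with $\Hom_{S_d}(L_1^{\otimes d},W_1^{\otimes d})$. So for every even or odd $z\in\Sc_\lam(W_1)$ there is $\xi\in\Sym^d\n$ with $\xi z_1=z$ and $\xi z_i=0$ for $i>1$. The $Z$-component of the relation $\xi\rho$ equals $\pm a_1\otimes z$ modulo $A(\V)\otimes Z^-$. Hence the generators $\Sc_\lam(W_1)$ are redundant. The triple $(L\oplus L_1,Y',Z^-\oplus Y''')$ satisfies (a) and (b) and has a smaller record. This proves the claim.

So a basis $\{y_j\}$ of $Y'$ generates $M(\V)_\p$, and the coefficients of all relations $\sum a_jy_j=0$ generate an ideal $\mathfrak c\subset\p O$. Apply $\xi\in\gl(\V)$ to such a relation and expand each $\xi y_j$ in the generators. We find that $\xi a_j\in\mathfrak c$. Thus the preimage of $\mathfrak c$ in $A(\V)$ is a stable ideal contained in $\p$. It is zero, and hence $\mathfrak c=0$.
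\end{proof}

\begin{corollary}\label{ctorsion}
Let $A$ be prime and let $T\subset M$ be finitely generated modules. If $T(\V)$ maps to zero in $\omega(M)$, then $\Ann T\ne0$.
\end{corollary}

\begin{proof}
Since $(M/T)(\V)_\p$ is free, the map $\omega(T)\to\omega(M)$ is injective. So $\omega(T)=0$, and the free module $T(\V)_\p$ vanishes. Therefore some even $a\notin\p$ kills a finite set of generators of $T$. By Lemma \ref{lann}, a power of $a$ kills $T(\V)$, and this power is nonzero.
\end{proof}

\section{The category $\hcf$}

\subsection{Definitions and notations}

We say that an object of $\cc$ has \emph{degree at most two} if it is a summand of a finite sum of copies of $\one$, $H$ and $H\otimes H$. In each symmetric pair $(\g,K)$ of \cite[Section 3.1]{E}, the Lie algebra $\g=\mathfrak k\oplus\p$ is such an object of a category $\cc=\Rep(K)$. A module over a Lie algebra $\fa\in\cc$ is \emph{finitely generated} if it is a quotient of $U(\fa)\otimes Y$ with $Y\in\cc$.

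\begin{definition}
A $(\g,K)$-module is a $\g$-module in $\Ind(\cc)$ on which $\mathfrak k$ acts in the natural way. It is a Harish-Chandra module if it is finitely generated and is killed by an ideal of finite codimension in the center of $U(\g)$. An ind-object $M$ has finite $K$-type if $\dim\Hom(Y,M)<\infty$ for all $Y\in\cc$. We write $\hcf$ for the category of Harish-Chandra modules of finite $K$-type.
\end{definition}

The bimodules of \cite{U1} correspond to the pair $(\gl_t\oplus\gl_t,GL_t)$. For a finitely generated module of finite $K$-type the condition on the center holds automatically. Indeed, if $Y$ generates $M$, then the action of a central element is determined by its action on $\Hom(Y,M)$.

\subsection{Passing to twisted commutative algebras}

For $N\in\Ind(\cc)$ define a polynomial functor $\Phi(N)$ over $\C$ by
$$
\Phi(N)_n=\Hom(H^{\otimes n},N).
$$
The functor $\Phi$ is exact and faithful, and the tensor product of morphisms makes it lax symmetric monoidal. So it takes commutative algebras to tca's, modules to modules, and distinct submodules to distinct submodules.

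\begin{lemma}\label{lreduction}
Let $\fa\in\cc$ have degree at most two, and let $N$ be a finitely generated $\Sym(\fa)$-module of finite $K$-type. Let $A$ be the subalgebra of $\Phi(\Sym\fa)$ generated by the degrees $0,1,2$, taken modulo the annihilator of $\Phi(N)$. Then $A$ is a quadratic tca and $\Phi(N)$ is a finitely generated $A$-module.
\end{lemma}

\begin{proof}
The module $N$ is generated by the images of finitely many maps $H^{\otimes i}\to N$, say with $i\le d$. The object $\fa$ is covered by maps $H^{\otimes a}\to\fa$ with $a\le2$. By semisimplicity, $\Phi(N)_n$ is spanned by compositions
$$
H^{\otimes n}\to H^{\otimes a_1}\otimes\dots\otimes H^{\otimes a_s}\otimes H^{\otimes i}\to N,
$$
where the first arrow is a Brauer diagram and the second is the action.

Draw such a composition as a graph. It has $n$ input vertices of valence one, $s$ vertices of valences $a_j\le 2$, and a marked vertex of valence $i$. A connected component without the marked vertex is a path or a cycle, so it contains at most two inputs. The marked component contains at most $i$ inputs. Up to a permutation of the inputs, the composition is the product of the elements defined by the components. Hence $\Phi(N)$ is generated over $A$ in degrees at most $d$.

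All the spaces $\Phi(N)_n$ are finite-dimensional, so $\Phi(N)$ is finitely generated. An element of $A_j$ is determined by the maps $\Phi(N)_i\to\Phi(N)_{i+j}$, $i\le d$, which it induces. So $A_0$, $A_1$ and $A_2$ are finite-dimensional.
\end{proof}

Thus we have to prove that quadratic tca's are noetherian. This takes the next three subsections, where we work over $k$.

\subsection{Koszul homology and descent}

Let $R$ be a finitely generated commutative $k$-algebra, placed in degree zero. Let $P$ be a polynomial functor of finite length with $P_0=0$, and put $S=R\otimes\Sym(P)$. Every finitely generated tca is a quotient of such an $S$.

For an $S$-module $M$, let $H_i(M)$ be the homology of the Koszul complex $M\otimes\Lambda^\bullet P$. It is killed by $P$, so it is a module over the noetherian tca $R$.

\begin{definition}
An $S$-module $M$ satisfies (FT) if every $H_i(M)$ is finitely generated over $R$. It is good if it is noetherian and all of its subquotients satisfy (FT).
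\end{definition}

If two terms of a short exact sequence satisfy (FT), then so does the third. The property also passes to direct summands. Hence good modules are closed under subquotients and extensions.

\begin{lemma}\label{lft}
Let $M$ be a finitely generated $S$-module.
\begin{enumerate}
\item If $M/N$ satisfies (FT), then $N$ is finitely generated.
\item If $S$ acts on $M$ through a noetherian quotient, then $M$ is good.
\item If all noetherian quotients of $M$ satisfy (FT), then $M$ is good.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The exact sequence $H_1(M/N)\to H_0(N)\to H_0(M)$ shows that $N/PN$ is finitely generated. The graded Nakayama lemma gives the claim.

(2) Let $N$ be a subquotient of $M$. The modules $N\otimes\Lambda^iP$ are finitely generated over the noetherian quotient, and hence so is $H_i(N)$.

(3) If $M$ is not noetherian, Zorn's lemma gives a submodule $N$ that is maximal among those which are not finitely generated. Then $M/N$ is noetherian, so it satisfies (FT), contrary to (1). Thus $M$ is noetherian and all its quotients satisfy (FT). The same then holds for its submodules and subquotients.
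\end{proof}

Let $X=\mathbb P^e_k$, with standard affine charts $X_0,\dots,X_e$. By a \emph{sheaf of $S$-modules} we mean a sequence $\cm=(\cm_n)$ of coherent sheaves on $X\times\operatorname{Spec}R$ with actions of the groups $S_n$, together with an action of $S\otimes\co_X$.

\begin{lemma}\label{lserre}
Let $M$ be a finitely generated $S$-module and let $\cm$ be a quotient of $M\otimes\co_X$. Suppose that for each $i$ the tca $S\otimes\co(X_i)$ acts on $\cm(X_i)$ through a noetherian quotient. Then for $j\gg0$ the module $\Gamma(X,\cm(j))$ satisfies (FT) and is a quotient of a finite sum of copies of $M$.
\end{lemma}

\begin{proof}
Say that a sheaf $\cn$ satisfies (FT) if each Koszul homology sheaf $\mathcal H_i(\cn)$ is nonzero in only finitely many degrees. By Lemma \ref{lft}(2), applied on the charts, $\cm$ satisfies (FT).

A sheaf $\cn$ satisfying (FT) is generated in finitely many degrees. So it is a quotient of some $S\otimes Y\otimes\co_X(-a)$ with $Y$ of finite length, and the kernel $\cn'$ again satisfies (FT). For $j\ge a$ and $p>0$, the group $H^p(X,\cn(j))$ embeds into $H^{p+1}(X,\cn'(j))$. Repeating this $e$ times, we obtain
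\begin{equation}\label{evanish}
H^p(X,\cn(j))=0\quad\text{for }p>0,\ j\gg0,
\end{equation}
with one bound on $j$ for all degrees.

Let $Y$ generate $M$, and apply \eqref{evanish} to the kernel of $S\otimes Y\otimes\co_X\to\cm$. We see that $M\otimes\Gamma(\co_X(j))\to\Gamma(\cm(j))$ is onto for $j\gg0$.

By \eqref{evanish} for $\cm$, the complex $\cm(j)\otimes\Lambda^\bullet P$ is, in each degree, a finite complex of acyclic coherent sheaves. So there is a spectral sequence
$$
H^p(X,\mathcal H_i(\cm)(j))\Longrightarrow H_{i-p}(\Gamma(\cm(j))).
$$
Its terms are finitely generated over $R$ by Serre's finiteness theorem, and they vanish for $p>e$. This proves (FT).
\end{proof}

\begin{corollary}\label{cdescent}
In the setting of Lemma \ref{lserre}, suppose that $M/N$ is good for every submodule $N\ne0$, and that $M\to\Gamma(X,\cm)$ is injective. Then $M$ is good.
\end{corollary}

\begin{proof}
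Take $G=\Gamma(\cm(j))$ and a surjection $M^{\oplus l}\to G$ as in the lemma. Multiplication by the $j$-th powers of the homogeneous coordinates embeds $\Gamma(\cm)$, and hence $M$, into $G^{\oplus(e+1)}$.

Choose a maximal set of summands of $M^{\oplus l}$ whose sum $M^{\oplus s}$ maps injectively to $G$. Every other summand maps to $G/M^{\oplus s}$ with a nonzero kernel, so its image is good. Hence $G/M^{\oplus s}$ is good. If $s=0$, then $G$ is good, and so is $M$. If $s>0$, then $M^{\oplus s}$ satisfies (FT), because $G$ does. So all quotients of $M$ satisfy (FT), and Lemma \ref{lft}(3) applies.
\end{proof}

\subsection{The basic case: a nonzero annihilator}

An \emph{algebra of $m$ forms} is a tca
$$
D=\Sym(Q_1\oplus\dots\oplus Q_m),\qquad Q_i\in\{\Sym^2,\Lambda^2\}.
$$
We denote its generators by $q_i(v,w)$. For a finite-dimensional even space $W$, the algebra $D(W)$ is the ring of functions on $m$-tuples of bilinear forms on $W$ of the prescribed symmetry types.

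We will show that $B\otimes D$ is noetherian for every finitely generated bounded tca $B$. Allowing the factor $B$ is what makes an induction on $m$ possible: a form of bounded rank can be moved from $D$ into $B$. In this subsection and the next we fix $A=B\otimes D$ with $m\ge1$, and we assume the following.
\begin{enumerate}
\item[(H1)] $B'\otimes D'$ is noetherian whenever $B'$ is finitely generated and bounded and $D'$ is an algebra of $m-1$ forms.
\item[(H2)] $(B/J)\otimes D$ is noetherian for every nonzero ideal $J\subset B$.
\end{enumerate}
To define Koszul homology we take $R=B_0$, and we let $P$ consist of the $Q_i$ and of generators of $B$ of positive degree.

\begin{theorem}\label{ttorsion}
Under (H1) and (H2), every finitely generated $A$-module $M$ with $\Ann M\ne0$ is good.
\end{theorem}

\begin{proof}
By Lemma \ref{lft}(3) we may assume that $M$ is noetherian. Suppose that it is not good. Passing to a quotient, we may assume that $M/N$ is good for all $N\ne0$. Then no nonzero submodule of $M$ is good. It follows that any two nonzero submodules intersect nontrivially, and that we may replace $M$ by any nonzero submodule.

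\emph{Step 1. An equation of minimal degree.}
Let $n$ be the least integer such that, for some nonzero $f\in A_n$, the ideal $(f)$ kills a nonzero submodule of $M$. Replace $M$ by this submodule. By (H2) and Lemma \ref{lft}(2), we have $f\notin B_n$.

The space $A_n$ is a direct sum of components. To specify one, we choose some disjoint pairs in $\{1,\dots,n\}$ and label each pair by one of the forms. The remaining points are the arguments of an element of $B$. After renumbering, $f$ has a nonzero component containing the pair $\{n-1,n\}$. Symmetrizing or antisymmetrizing $f$ in these two arguments, we may assume that
\begin{equation}\label{ef}
f(u,v,w)=\sum_{i=0}^eh_i(u)\,q_i(v,w)+g(u,v,w),\qquad h:=h_0\ne0.
\end{equation}
Here $u=(u_1,\dots,u_{n-2})$ and $h_i\in A_{n-2}$. The forms $q_0,\dots,q_e$, suitably renumbered, all have the same symmetry type $Q$. The element $g$ has this symmetry in $v,w$, and none of its components contains the pair $\{n-1,n\}$.

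By the minimality of $n$, the ideal $(h)$ kills no nonzero submodule of $M$. The same is then true of its powers.

\emph{Step 2. Inverting $h$.}
For each $\eps\in(\Z/2)^{n-2}$ such that $h_\eps$ is even, consider the map of $A$-modules
$$
M(W)\to M_\eps(W):=M(L_\eps\oplus W)[h_\eps^{-1}],\qquad W=k^\infty .
$$
We claim that one of these maps is injective. Otherwise the intersection $N$ of their kernels is nonzero. It is finitely generated, so by Lemma \ref{lann} every even $h_\eps$ is nilpotent modulo $\Ann N$. The odd $h_\eps$ have square zero. By Lemma \ref{lparity} for the tca $A/\Ann N$, a power of $(h)$ kills $N$. This contradicts Step 1.

Fix $\eps$ such that $M\to M_\eps$ is injective. Put $L=L_\eps$, and from now on let $u$ be the basis of $L$.

\emph{Step 3. A combination of the forms is bounded on $M_\eps$.}
We have
$$
A(L\oplus W)[h(u)^{-1}]=B'(W)\otimes D(W),
$$
where
$$
B'(W)=\bigl(B(L\oplus W)\otimes D(L)\otimes\Sym(L^{\oplus m}\otimes W)\bigr)[h(u)^{-1}].
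$$
The functor $B'$ is bounded, say with bound $r$. Let $I_r\subset\Sym(Q)$ be the sum of the constituents $\Sc_\lam$ with $\lam_{r+1}>r$. It is an ideal by the Littlewood--Richardson rule, and $\Sym(Q)/I_r$ is bounded.

Let $A[x_1,\dots,x_e]$ act on $M_\eps$ by sending $x_i$ to the even element $h_i(u)/h(u)$. Put $q_x=q_0+\sum_{i\ge1}x_iq_i$. By \eqref{ef}, for $v,w\in W$ the element $q_x(v,w)$ acts on $M_\eps$ as
$$
-g(u,v,w)/h(u)\in B'(W).
$$
So the copy of $\Sym(Q)$ generated by $q_x$ acts through an equivariant homomorphism $\Sym(Q)\to B'$. Therefore its ideal $I_r(q_x)$ acts by zero. By Step 2, the map
\begin{equation}\label{einj}
M\to M[x]/I_r(q_x)M[x]
\end{equation}
is injective.

\emph{Step 4. Descent.}
Let $X=\mathbb P^e$ be the space of lines in the span of $q_0,\dots,q_e$. The tautological line bundle gives a subalgebra $\Sym(Q\otimes\co_X(-1))$ of $A\otimes\co_X$. Its constituents with $\lam_{r+1}>r$ generate an ideal $\mathcal I\subset A\otimes\co_X$. Put $\cm=(M\otimes\co_X)/\mathcal I(M\otimes\co_X)$.

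On the chart $X_0=\operatorname{Spec}k[x]$ we can replace the generator $q_0$ by $q_x$. This gives
$$
\bigl((A\otimes\co_X)/\mathcal I\bigr)(X_0)\simeq\bigl(B[x]\otimes\Sym(Q)/I_r\bigr)\otimes D',
$$
where $D'$ is an algebra of $m-1$ forms. The first factor is finitely generated and bounded, so this tca is noetherian by (H1). The same holds on the other charts. The map $M\to\Gamma(X,\cm)$ is injective by \eqref{einj}. Corollary \ref{cdescent} now shows that $M$ is good, a contradiction.
\end{proof}

\subsection{The general case}

Let $L$ be a finite-dimensional even space, and let $z=(z_1,\dots,z_m)$ be a tuple of forms on $L$ of the prescribed symmetry types. For a superspace $W$ we define a homomorphism
$$
\pi\colon A(L\oplus W)\to A(W).
$$
On $B$ it is induced by the projection $L\oplus W\to W$. On $D$ it is given by
$$
q_i(l+w,l'+w')\mapsto z_i(l,l')+q_i(w,w').
$$
For an $A$-module $M$ put
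$$
(\Sigma M)(W)=A(W)\otimes_{A(L\oplus W)}M(L\oplus W).
$$
The functor $\Sigma$ is right exact. Since $\pi$ is the identity on $A(W)$, the inclusion $W\subset L\oplus W$ gives a map of $A$-modules $M\to\Sigma M$.

Let $Y$ have finite length and be concentrated in degree $d$. Then $Y(L\oplus W)=Y(W)\oplus Y^-(W)$, where $Y^-$ has finite length and degrees less than $d$. If $Y$ generates $M$, then $Y\oplus Y^-$ generates $\Sigma M$.

\begin{lemma}\label{ltop}
Let $M=(A\otimes Y)/N$, with $Y$ as above. For a suitable choice of $(L,z)$, the quotient of $\Sigma M$ by the submodule generated by $Y^-$ is isomorphic to $D\otimes M'$, where $M'$ is a finitely generated $B$-module.
\end{lemma}

\begin{proof}
View elements of $(A\otimes Y)(k^\infty)$ as polynomials in the entries of the forms, with coefficients in $(B\otimes Y)(k^\infty)$. The coefficients of the elements of $N(k^\infty)$ span a $B$-submodule $N^c\subset B\otimes Y$, and $N\subset D\otimes N^c$. By Lemma \ref{lbounded}, $N^c$ is generated by coefficients of elements of $N(W_0)$ for some finite-dimensional even space $W_0$.

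Take $L=(W_0\oplus W_0^*)^{\oplus m}$. Let $z_i$ be the standard symmetric or skew-symmetric form on the $i$-th summand, extended by zero. Every tuple $\beta$ of forms on $W_0$ is the pullback of $z$ under the map
$$
\varphi_\beta\colon W_0\to L,\qquad w\mapsto\bigl(w,\tfrac12\beta_i(w,\cdot)\bigr)_{i}.
$$

The quotient in question is $(A\otimes Y)/N'$, where $N'(W)$ is the image of $N(L\oplus W)$ under $\pi$ and the projection $Y(L\oplus W)\to Y(W)$. Since $N\subset D\otimes N^c$, we have $N'\subset D\otimes N^c$.

Conversely, let $\rho(q)\in N(W_0)$. Apply the map $W_0\to L\oplus W_0$, $w\mapsto\varphi_\beta(w)+w$, and then project. The coefficients do not change, so the result is the translate $\rho(q+\beta)$. Thus $N'(W_0)$ contains all translates of $\rho$, and hence all its partial derivatives. The Taylor formula
$$
\rho(0)=\sum_\alpha\frac{(-q)^\alpha}{\alpha!}\,\partial^\alpha\rho(q),
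$$
applied to $\rho$ and to its derivatives, shows that $N'(W_0)$ contains all coefficients of $\rho$. So $N'=D\otimes N^c$, and we take $M'=(B\otimes Y)/N^c$.
\end{proof}

\begin{lemma}\label{lkernel}
Let $A$ be prime, and let $T$ be the kernel of $M\to\Sigma M$. Then $T(\V)$ maps to zero in $\omega(M)$.
\end{lemma}

\begin{proof}
It is enough to treat $T(W)$ for a finite-dimensional coordinate subspace $W\subset\V$. Let $\zeta\colon A(\V)\to\overline\kappa$ be the natural map to an algebraic closure of $\kappa$. We will find an even linear map $\psi\colon L\to\overline\kappa\otimes\V$ such that $\psi+\mathrm{id}\colon L\oplus W\to\overline\kappa\otimes\V$ pulls $\zeta$ back to $\zeta\circ\pi$. The induced map $M(L\oplus W)\to\overline\kappa\otimes_\kappa\omega(M)$ then factors through $(\Sigma M)(W)$. It extends the natural map on $M(W)$, so the lemma follows.

On generators, the requirement on $\psi$ consists of two conditions.
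\begin{enumerate}
\item[(a)] The map $\zeta$ kills $q_i(\psi(L),W)$ for all $i$. It also kills each generator of $B$ evaluated on vectors of $\psi(L)\cup W$, at least one of which lies in $\psi(L)$.
\item[(b)] The pullback of the form $\zeta(q_i)$ under $\psi$ is $z_i$ for all $i$.
\end{enumerate}

Let $V'$ be the span of the even basis vectors outside $W$. Let $\kappa_0\subset\kappa$ be the subfield generated by the image of $B(\V)$ and by all entries of the forms $q_i$ except those on $V'\times V'$. Since $A=B\otimes D$, the tuple of forms $\zeta(q_i)|_{V'}$ is generic over $\kappa_0$.

Condition (a), viewed as a condition on a subspace, is defined over $\kappa_0$. A finite-dimensional subspace of $\overline\kappa_0\otimes V'$ satisfying it can always be enlarged. Indeed, a new vector has to solve finitely many homogeneous equations of positive degree in an infinite-dimensional complement. So there is a subspace $L_1\subset\overline\kappa_0\otimes V'$ of dimension $(m+1)\dim L$ satisfying (a). The restriction of our tuple to $L_1$ is generic over $\overline\kappa_0$.

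It remains to show that $z$ is a pullback of the generic tuple on $L_1$. Write $L_1=L\oplus L_2$. Consider the morphism
$$
(\theta,\beta)\mapsto(1+\theta)^*\beta,
$$
where $\theta\in\Hom(L,L_2)$ and $\beta$ is a tuple of forms on $L_1$ with $\beta|_L=z$. Choose $\beta$ so that the map $L_2\to(L^*)^{\oplus m}$ which it defines is onto. Then every tuple on $L$ has the form $\beta(\theta\,\cdot,\cdot)+\beta(\cdot,\theta\,\cdot)$, so the differential at $(0,\beta)$ is onto. Hence the morphism is dominant, and the generic tuple on $L_1$ equals $(1+\theta)^*\beta$ for some $\theta,\beta$ defined over $\overline\kappa$. We take $\psi=(1-\theta)|_L$.
\end{proof}

\begin{theorem}\label{tgeneric}
Under (H1) and (H2), the tca $A$ is noetherian.
\end{theorem}

\begin{proof}
Suppose first that $IJ=0$ for some nonzero ideals $I,J$, which we may take finitely generated. If $M$ is finitely generated, then $JM$ and $M/JM$ are good by Theorem \ref{ttorsion}, and so is $M$. Hence we may assume that $A$ is prime.

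We prove by induction on $d$ that every module finitely generated in degrees at most $d$ is good. For $d=-1$ there is nothing to prove. This class of modules is closed under quotients, so by Lemma \ref{lft}(3) it is enough to check (FT) for each of its members $M$. The generators of degree less than $d$ generate a good submodule. So we may assume that $M$ is generated by a functor $Y$ concentrated in degree $d$.

Choose $(L,z)$ as in Lemma \ref{ltop}. The Koszul complex of $D$ resolves $k$, so the Koszul homology of $D\otimes M'$ is that of the $B$-module $M'$. Thus $D\otimes M'$ satisfies (FT), by Lemmas \ref{lbounded} and \ref{lft}(2). The submodule of $\Sigma M$ generated by $Y^-$ is good by induction. Hence $\Sigma M$ satisfies (FT).

The cokernel of $M\to\Sigma M$ is generated by $Y^-$, so it is good as well. Therefore the image $M/T$ of this map satisfies (FT). By Lemma \ref{lft}(1), the kernel $T$ is finitely generated. By Lemma \ref{lkernel} and Corollary \ref{ctorsion} we have $\Ann T\ne0$, so $T$ is good by Theorem \ref{ttorsion}. Thus $M$ satisfies (FT).
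\end{proof}

\begin{theorem}\label{ttca}
Over a field of characteristic zero, every quadratic tca is noetherian. More generally, so is its tensor product with any finitely generated bounded tca.
\end{theorem}

\begin{proof}
A tca finitely generated in degrees $0$ and $1$ is bounded, by Theorem \ref{thook}. So every algebra in the statement is a quotient of some $B\otimes D$, where $B$ is finitely generated and bounded and $D$ is an algebra of $m$ forms.

We use induction on $m$. The case $m=0$ is Lemma \ref{lbounded}. Let $m\ge1$, so that (H1) holds, and suppose that $B\otimes D$ is not noetherian. By Lemma \ref{lbounded} there is an ideal $J\subset B$ that is maximal among those for which $(B/J)\otimes D$ is not noetherian. Then $B/J$ satisfies (H2), which contradicts Theorem \ref{tgeneric}.
\end{proof}

\subsection{Bimodules of infinite $K$-type}

We now check that the hypothesis on $K$-types cannot be dropped. Let $\chi$ be a central character of $U(\gl_t)$ and let $U_\chi$ be the corresponding central quotient.

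\begin{lemma}\label{lcounter}
For every $\chi$, the category $HC_{\chi,\chi}$ contains a bimodule that is not noetherian.
\end{lemma}

\begin{proof}
The bimodule $U_\chi$ does not have finite $K$-type \cite[Remark 3.21]{E}. So $\Hom(\one,U_\chi\otimes Y)$ is infinite-dimensional for some $Y\in\Rep(GL_t)$. As in \cite{U1}, let $N=(U_\chi\otimes Y)_\chi\in HC_{\chi,\chi}$ be the largest quotient of $U_\chi\otimes Y$ with left central character $\chi$.

The left and right actions of $U(\gl_t)$ agree on a copy of $\one$. Hence the left center already acts by $\chi$ on $\Hom(\one,U_\chi\otimes Y)$, and this space equals $\Hom(\one,N)$. For the same reason, each copy of $\one$ in $N$ generates a quotient of $U_\chi$. Since $\Hom(\one,U_\chi)=\C$, a subspace $F\subset\Hom(\one,N)$ generates a subbimodule $N_F$ with $\Hom(\one,N_F)=F$. An infinite increasing chain of subspaces therefore gives an infinite increasing chain of subbimodules.
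\end{proof}

\subsection{Summary}

Combining Lemma \ref{lreduction} with Theorem \ref{ttca}, we obtain the result announced in the introduction.

\begin{theorem}\label{tmain}
Let $\fa\in\cc$ be a Lie algebra of degree at most two, and let $M\in\Ind(\cc)$ be a finitely generated $\fa$-module of finite $K$-type. Then $M$ is noetherian, and it has a resolution
$$
\cdots\to U(\fa)\otimes Y_1\to U(\fa)\otimes Y_0\to M\to0,\qquad Y_i\in\cc .
$$
In particular, for every classical symmetric pair $(\g,K)$ with non-integer parameters, $\hcf$ is a Serre subcategory of the category of $(\g,K)$-modules, and all its objects are noetherian and finitely presented. The bimodules of finite $K$-type in each $HC_{\chi,\psi}$ form an abelian category.
\end{theorem}

\begin{proof}
By Lemma \ref{lreduction} and Theorem \ref{ttca}, every finitely generated $\Sym(\fa)$-module of finite $K$-type is noetherian.

Choose a generating subobject $Y\subset M$ with $Y\in\cc$, and put $F_iM=F_iU(\fa)\cdot Y$, where $F$ is the PBW filtration. Then $\gr M$ is a finitely generated module over $\gr U(\fa)=\Sym(\fa)$. It is isomorphic to $M$ as an ind-object, so it is noetherian. Two nested submodules of $M$ with the same associated graded module coincide. Hence $M$ is noetherian.

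The terms of the Koszul complex $\gr M\otimes\Lambda^\bullet\fa$ are finitely generated and have finite $K$-type, so they are noetherian too. Its homology objects $Y_i$ are therefore finitely generated. They are killed by $\fa$, so they lie in $\cc$. The minimal graded free resolution of $\gr M$ has terms $\Sym(\fa)\otimes Y_i$. Lift its first map to a filtered surjection $U(\fa)\otimes Y_0\to M$. The associated graded module of the kernel is the first syzygy of $\gr M$. So we can lift the second map in the same way, and so on. This gives the resolution.

Finally, finite $K$-type and finite generation now pass to submodules, quotients and extensions, and the condition on the center follows from them.
\end{proof}

\begin{remark}
Unlike in the classical case, the objects of $\hcf$ can have infinite length. Take the pair $(\gl_{t+s},GL_t\times GL_s)$, with tautological objects $V_1,V_2$. The parabolic Verma module induced from $\one$ is $\bigoplus_\lam\Sc_\lam(V_1^*)\otimes\Sc_\lam(V_2)$. The formulas for the action contain no closed loops, so they do not depend on $t$ and $s$. The composition series in integer rank \cite{FK} then shows that, for each $r$, the summands with $\lam_r\ge r$ form a submodule.
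\end{remark}

\noindent\textit{Examples.}
(1) Let $\g$ be $\gl_t$, $\mathfrak o_t$ or $\mathfrak{sp}_t$, and let $I\subset U(\g)$ be an ideal such that $U(\g)/I$ has finite $K$-type. The bimodules $\underline{\operatorname{End}}(\boldsymbol\lam)$ of \cite{U2} are quotients of this kind. Then $I$ is finitely generated, and so is every submodule of a finitely generated $U(\g)/I$-module.

(2) Parabolic Verma modules in complex rank, studied in \cite{E,W}, have finite multiplicities over the Levi subgroup. So they are noetherian for all values of the highest weight.

(3) For each $m$, every ideal in the coordinate ring of $m$-tuples of infinite matrices that is stable under simultaneous congruence is generated by finitely many $GL_\infty$-orbits. The same holds for each of its syzygy modules. This is Theorem \ref{ttca} for the tca $\Sym((k^\infty\otimes k^\infty)^{\oplus m})$.

\end{document}
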